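# Homological stability and isotopy for homeomorphisms of 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove homological stability, under connected sum with $S^2\times S^2$, for homeomorphism groups of oriented 4-manifolds with virtually polycyclic fundamental group. When this group is torsion-free, we prove that pseudo-isotopy implies isotopy once the manifold has a number of $S^2\times S^2$ summands depending only on the group. This determines the topological mapping class group of every closed oriented 4-manifold with $\pi_1\cong\mathbb Z$ and $b_2-|\mathrm{sign}|\ge 26$. We also show that a diffeomorphism can be topologically isotopic to the identity without being stably smoothly isotopic to it.

## 1. Introduction

Unless stated otherwise, manifolds are topological, connected and oriented, and homeomorphisms, isotopies and pseudo-isotopies of compact manifolds fix the boundary. Write
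$$\mathbb S=S^2\times S^2,\qquad M_n=M\# n\mathbb S,\qquad W_n=D^4\#n\mathbb S,\qquad \Gamma(M)=\pi_0\mathrm{Homeo}_\partial(M).$$
If $\partial M\neq\emptyset$, extension by the identity over $M_{n+1}=M_n\natural W_1$ defines the *stabilisation map*.

### Previous results

For simply connected 4-manifolds, pseudo-isotopy implies topological isotopy and $\Gamma(M)$ is known. This is due to Perron and Quinn [Pe, Q2, GGHKP], and to Orson–Powell [OP] for general boundaries.

For other fundamental groups, pseudo-isotopy need not imply isotopy. Budney and Gabai showed that the smooth and topological mapping class groups of $S^1\times D^3$ are infinitely generated [BG1, BG2]. Niu [Ni] extended their smooth invariant to 1-handlebodies. Further lower bounds are due to Watanabe [Wat], Lin–Xie–Zhang [LXZ], Galvin–Nonino [GN] and Cha [Ch].

The available upper bounds concern weaker relations than isotopy. Stong and Wang [SW] classified homeomorphisms of closed 4-manifolds with $\pi_1\cong\mathbb Z$ up to pseudo-isotopy. Gabai [Ga2] showed that a smooth pseudo-isotopy with vanishing $\mathrm{Wh}_2$ obstruction gives an isotopy after a number of stabilisations that depends on the pseudo-isotopy. To my knowledge, $\Gamma(M)$ has not been determined for any closed non-simply connected 4-manifold.

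In even dimensions at least six, homological stability was proved for diffeomorphisms by Galatius–Randal-Williams [GRW] and Friedrich [Fr], and for homeomorphisms by Kupers [Ku]. In dimension four it fails for diffeomorphisms, by Konno–Lin [KL]. As far as I know, it was open for homeomorphisms even for the manifolds $W_n$.

### New results

Let $\pi$ be a virtually polycyclic group of Hirsch length $h$. Put $c=4$ if $\pi$ is trivial, and $c=h+7$ otherwise.

**Theorem A.** *Let $M$ be a compact 4-manifold with $\partial M\ne\emptyset$ and $\pi_1M\cong\pi$. The stabilisation map*
$$H_k(B\mathrm{Homeo}_\partial(M_n);\mathbb Z)\longrightarrow H_k(B\mathrm{Homeo}_\partial(M_{n+1});\mathbb Z)$$
*is surjective for $n\ge 2k+c-2$ and bijective for $n\ge 2k+c-1$.*

For simply connected $M$ the isomorphism range is $n\ge2k+3$, as in high dimensions.

**Theorem B.** *Suppose also that $\pi$ has no element of order two. For $n\ge c+4$, the map $\Gamma(M_n)\to\Gamma(M_{n+1})$ is injective. It restricts to an isomorphism between the subgroups acting trivially on $\pi_1$ and $\pi_2$.*

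**Theorem C.** *Let $M$ be a compact 4-manifold, closed or not, whose fundamental group is torsion-free and virtually polycyclic of Hirsch length $h$. If $n\ge h+11$, then pseudo-isotopic homeomorphisms of $M_n$ are isotopic.*

**Corollary D.**

1. *Let $M$ be a closed 4-manifold with $\pi_1M\cong\mathbb Z$ and $b_2(M)-|\mathrm{sign}\,M|\ge26$. Then homotopic homeomorphisms of $M$ are isotopic. Orientation-preserving mapping classes are classified by their action on $\pi_1$ and $\pi_2$ and by the $\mathbb Z/2$ invariant of Stong–Wang.*
2. *For $n\ge12$, the orientation-preserving mapping classes of $(S^1\times S^3)\#n\mathbb S$ that act trivially on $\pi_1$ form the group*
$$\mathbb Z/2\times \big(U_{2n}(\mathbb Z[t^{\pm1}])/\langle t\rangle\big),$$
*where $U_{2n}$ is the isometry group of the hyperbolic hermitian form of rank $2n$.*
3. *The map $\Gamma(S^1\times D^3)\to\Gamma((S^1\times D^3)\#12\,\mathbb S)$ is trivial.*

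To pass from Theorem B to Theorem C we prove the following, for any fundamental group.

**Theorem E.** *Let $M$ be a compact smooth 4-manifold, not necessarily orientable, with $\partial M\neq\emptyset$. Let $f$ be a homeomorphism that is topologically pseudo-isotopic to the identity. Then some stabilisation of $f$ is topologically isotopic to a diffeomorphism that is smoothly pseudo-isotopic to the identity.*

Combined with an example of Orson, Powell and Randal-Williams, this answers the question that motivates [OPRW].

**Corollary F.** *There is a diffeomorphism of a closed smooth 4-manifold that is topologically isotopic, but not stably smoothly isotopic, to the identity.*

The constants are unlikely to be optimal. We do not compute $\Gamma(S^1\times D^3)$ itself, and Theorems A–C do not cover nonabelian free groups.

### The main idea

Following [GRW], we study a complex of disjoint $\mathbb S$ summands. In high dimensions its connectivity follows from algebra and the Whitney trick. In dimension four, the complement of a family of intersecting spheres has an uncontrolled fundamental group, so Freedman's theorem cannot be applied there.

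Lemma 3.2 controls this group using finger moves *only between summands that already intersect*. Such moves preserve every disjointness relation, so they are compatible with the complex. We then remove the intersections from a null-homotopy by induction.

## 2. Preliminaries

### 2.1. Four-dimensional tools

We use isotopy extension [EK] and the following results.

**(T1)** [FQ, Chapters 8 and 9]. Locally flat surfaces have unique normal bundles and can be made transverse by small isotopies. A smoothing near a closed set extends over the manifold if the complement has no relatively compact component. An embedded 1-handle that is smooth near its ends can be isotoped, relative to its ends, to be smooth near its core. A compact 4-manifold with vanishing Kirby–Siebenmann invariant is smoothable after stabilisation.

**(T2)** [FQ, PRT]. Suppose $\pi_1M$ is good, for example virtually polycyclic. Let $\lambda$ be the equivariant intersection form. Any $x,y\in\pi_2M$ with $\lambda(x,x)=\lambda(y,y)=0$ and $\lambda(x,y)=1$ are represented by the two factors of a connected summand $\mathbb S$ of $M$. (Since $M$ is oriented, the conditions on Wall's form $\mu$ follow from those on $\lambda$.)

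**(T3)** [Pe, Q2, GGHKP, OP, Wal]. The group $\Gamma(W_n)$ acts faithfully on $H_2(W_n)$, and each of its elements is represented by a diffeomorphism.

### 2.2. Algebra

We use quadratic modules over $\mathbb Z\pi$ with involution $g\mapsto g^{-1}$, sign $+1$ and minimal form parameter. Let $\mathbb H$ be the hyperbolic plane. The Witt index $g(P)$ is the supremum of the $m$ for which $\mathbb H^m$ embeds in $P$. The stable Witt index is
$$\bar g(P)=\sup_m\big(g(P\oplus \mathbb H^m)-m\big),$$
so that $\bar g(P\oplus\mathbb H)=\bar g(P)+1$. Let $A(P)$ be the simplicial complex whose vertices are the hyperbolic pairs in $P$ and whose simplices are the finite sets of mutually orthogonal pairs.

**Proposition 2.1.** *If $k\ge-1$ and $\bar g(P)\ge2k+c$, then $A(P)$ is $k$-connected.*

*Proof.* By compactness we may assume that $P$ is finitely generated. For trivial $\pi$ the statement is [GRW, Theorem 3.2].

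In general, $\mathbb Z\pi$ has unitary stable rank at most $u=h+3$ [CS]. Friedrich [Fr, §3] proves that the poset of ordered simplices of $A(P)$ is $k$-connected when $g(P)\ge 2k+u+3$. A total order on the vertices exhibits $A(P)$ as a retract of this poset.

It remains to see that $g=\bar g$ when $\bar g\ge u+2$. Suppose $g(P'\oplus\mathbb H)\ge m+1\ge u+3$. Then $A(P'\oplus\mathbb H)$ is connected. Adjacent vertices are exchanged by an isometry, so all vertices have isometric orthogonal complements. Hence $g(P')\ge m$. Apply this repeatedly. ∎

We will use the following observation twice.

**Lemma 2.2.** *Let $\dim K\le k$, and let $\phi,\phi'\colon K\to X$ be simplicial maps that differ only at a vertex $z$. Suppose the link of $z$ maps into a $(k-1)$-connected subcomplex $L$ contained in the links of both $\phi(z)$ and $\phi'(z)$. Then $\phi\simeq\phi'$.*

*Proof.* On the star of $z$ both maps factor through the suspension of $L$, which is $k$-connected. So they are homotopic there relative to the link. ∎

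### 2.3. The complex of summands

Let $\mathcal M$ be the class of 4-manifolds $M$ with $\pi_1M\cong\pi$ in which a neighbourhood of $\partial M$ is identified with an open subset of $\mathbb R^4_+=\mathbb R^3\times[0,\infty)$. We require $\partial M\subset\mathbb R^3$ to be nonempty and simply connected, so that it can serve as a basepoint. A compact manifold with boundary gives a member of $\mathcal M$ if we delete all of its boundary except one chart.

For $M\in\mathcal M$, let $P(M)\subset\pi_2M$ be the kernel of $w_2$, with its forms $\lambda$ and $\mu$. Put $A(M)=A(P(M))$ and $\gamma(M)=\bar g(P(M))$. Let $G(M)$ be the discrete group of homeomorphisms with compact support in the interior. Let $G^0(M)$ be the subgroup of those isotopic to the identity with such support.

In $Q=\mathbb R^4_+\#\mathbb S$, let $a$ and $b$ be the two factor spheres. Join their crossing point to $0\in\partial Q$ by a smooth arc, the *tether*, which is vertical near $0$ and has interior disjoint from $a\cup b\cup\partial Q$. Let $C$ be the union of $a$, $b$ and the tether.

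A *vertex* of $M$ is a germ $v$ along $C$ of an open embedding into $M$ which, near $0$, is translation by a point of $\partial M$. That point is the *foot* of $v$. The *core* of $v$ is $|v|=v(C)$. The tether determines a hyperbolic pair $[v]\in A(M)$, the *class* of $v$.

Let $X(M)$ be the complex whose simplices are the finite sets of vertices with disjoint cores. For any set $\sigma$ of vertices, $|\sigma|$ denotes the union of their cores.

The set $C$ has arbitrarily small closed regular neighbourhoods $R\cong W_1$ whose frontier is a 3-ball. Thus a vertex $v$ splits off a boundary connected summand. Both $M-|v|$ and $M-v(R)$ lie in $\mathcal M$, and their quadratic modules are $[v]^\perp$. The stabiliser of a simplex $\sigma$ in $G(M)$ is $G(M-|\sigma|)$.

**Swaps.** Let $Q_2=\mathbb R^4_+\#2\mathbb S$, with two standard vertices that are horizontal translates of each other. Moving them around each other gives a compactly supported diffeomorphism of $Q_2$ that exchanges them. Its restriction to $\partial Q_2$ is compactly isotopic to the identity.

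For an edge $\{v,w\}$ of $X(M)$, thicken the union of $|v|$, $|w|$ and an arc in $\partial M$ joining the feet. This gives an embedding $Q_2\to M$ taking the standard vertices to $v,w$. We obtain a *swap* of $v$ and $w$, supported in any given neighbourhood of $|v|\cup|w|\cup\partial M$.

## 3. Connectivity

A finite set of vertices is *generic* if distinct cores meet in finitely many points, each of which is a transverse intersection of exactly two spheres and lies on no tether. It is *orthogonal* if distinct members have orthogonal classes. A generic orthogonal set $\sigma$ is *negligible* if the surjection $\pi_1(M-|\sigma|)\to\pi_1M$ is an isomorphism.

**Lemma 3.1.** *If $\sigma$ is generic and orthogonal, the kernel $N$ of $\pi_1(M-|\sigma|)\to\pi_1M$ is perfect. If $\sigma$ is negligible, then $M-|\sigma|\in\mathcal M$ and $\gamma(M-|\sigma|)\ge\gamma(M)-\#\sigma$.*

*Proof.* Let $U$ be the preimage of $M-|\sigma|$ in the universal cover $\widetilde M$, so $\pi_1U=N$. By duality, $H_2(\widetilde M,U)$ is free abelian on the lifts of the spheres of $\sigma$. In the exact sequence
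$$H_2(U)\to H_2(\widetilde M)\to H_2(\widetilde M,U)\to H_1(U)\to0,$$
the second map records intersection numbers with these lifts. It is onto because the spheres form a hyperbolic basis of a submodule. So $H_1(U)=0$.

If $N=1$, then $H_2(U)=\pi_2(M-|\sigma|)$, and this maps onto the orthogonal complement of that submodule. The map preserves intersection forms, so hyperbolic submodules lift, also after adding copies of $\mathbb H$. ∎

**Lemma 3.2.** *Let $V$ be a generic set of vertices and let $\sigma\subset V$ be orthogonal. Then $\sigma$ can be made negligible by finitely many finger moves, each between two distinct members of $\sigma$ whose cores already meet. Disjoint cores in $V$ stay disjoint throughout. At the end, $V$ is generic and its negligible subsets are still negligible.*

*Proof.* Put $\Pi=\pi_1(M-|\sigma|)$. For $v\in\sigma$, let $N_v\subset \Pi$ be the normal closure of the meridians of its two spheres. Then $N=\prod_vN_v$. Write $v\sim w$ if $v\ne w$ and their cores meet.

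The meridians of $v$ are null-homotopic in $v(R)-|v|$, because each sphere has a geometric dual. So they die if we put back the cores of all $w\sim v$. Hence
$$N_v\subset\prod_{w\sim v}N_w.\tag{1}$$

Let $L=\prod_{v\sim w}[N_v,N_w]$. In $\Pi/L$, the image of $N_v$ commutes with the image of the right side of (1), so it is abelian. Therefore $N/L$ is a product of finitely many abelian normal subgroups, and it is nilpotent by Fitting's theorem. It is also perfect, by Lemma 3.1. So $N=L$.

Since $N$ is normally generated in $\Pi$ by finitely many meridians, it is normally generated by finitely many commutators $[m,m']$. Here $m$ and $m'$ are conjugates of meridians of vertices $v\sim w$.

Each such commutator specifies an arc from a sphere of $v$ to a sphere of $w$. Choose these arcs disjoint, with interiors missing all cores of $V$. By Casson's lemma [Ca, Lecture I], a finger move along such an arc changes the fundamental group of the complement by imposing the relation $[m,m']=1$. After these moves $\sigma$ is negligible.

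Each move is an isotopy of one vertex $v$ that creates intersections only with $w$. For any subset of $V$, it replaces the group of the complement by a quotient, compatibly with the map to $\pi$. This proves the remaining claims. ∎

**Theorem 3.3.** *If $M\in\mathcal M$, $k\ge-1$ and $\gamma(M)\ge2k+c$, then $X(M)$ is $k$-connected.*

*Proof.* We induct on $k$, for all $M\in\mathcal M$ at once. By (T2), every vertex of $A(M)$ is the class of a vertex of $X(M)$, with any prescribed foot. This settles $k=-1$.

Let $k\ge0$ and let $\phi\colon S^k\to X(M)$ be simplicial, with image $K$.

*Step 1: moving vertices.* Move one vertex $v$ of $K$ through vertices $v_t$ by an ambient isotopy, which may move the foot. Suppose its core stays disjoint from those of its neighbours in $K$. We claim that the homotopy class of $\phi$ does not change.

Given $t$, choose $R$ so small that $v_t(R)$ misses those neighbours. For $t'$ near $t$ we have $|v_{t'}|\subset v_t(R)$. The complex $X(M-v_t(R))$ is $(k-1)$-connected by induction, so Lemma 2.2 applies to $v_t$ and $v_{t'}$. Compactness of the interval proves the claim.

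By (T1) we may therefore assume that the vertex set $V_0$ of $K$ is generic.

*Step 2: an algebraic null-homotopy.* Form a complex $J$ whose vertex set is the disjoint union of $V_0$ and the vertex set of $A(M)$. Its simplices are the sets that map bijectively to simplices of $A(M)$. Thus $J$ is a complete join over $A(M)$, and it contains $K$.

By Proposition 2.1, $A(M)$ is $k$-connected and the link of each $p$-simplex is $(k-p-1)$-connected. Complete joins inherit these properties [HW, Proposition 3.5]. So $\phi$ extends to a simplicial map $D^{k+1}\to J$, with finite image $K'$.

Realise the additional vertices of $K'$ by (T2), and perturb them so that all the vertices together form a generic set. Every simplex of $K'$ is now an orthogonal set.

*Step 3: finger moves.* Apply Lemma 3.2 to each simplex of $K'$ in turn. Afterwards all of them are negligible. By Step 1, the homotopy class of $\phi$ in $X(M)$ has not changed.

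*Step 4: removing intersections.* Let $X^+$ be the complex of nonempty sets $\sigma\cup\rho$, where $\sigma$ is a simplex of $K'$ or is empty, and $\rho$ is a simplex of $X(M)$ with cores disjoint from $|\sigma|$ or is empty. It contains $X(M)$ and $K'$, so $\phi$ is null-homotopic in $X^+$.

Call a simplex $\tau$ of $X^+$ *bad* if each of its cores meets another of its cores. The simplices with no bad face are exactly those of $X(M)$. The union of two bad faces of a simplex is bad.

A bad simplex $\tau$ lies in $K'$. So it is negligible, and its dimension $j$ satisfies $1\le j\le k+1$. Consider the simplices $\rho$ in its link such that every bad face of $\tau\cup\rho$ lies in $\tau$. They form exactly $X(M-|\tau|)$. By Lemma 3.1,
$$\gamma(M-|\tau|)\ge2k+c-j-1\ge2(k-j)+c,$$
so this complex is $(k-j)$-connected by induction.

These are the hypotheses of the bad simplex lemma [HV, Proposition 2.1], whose conclusion is that the pair $(X^+,X(M))$ is $(k+1)$-connected. Hence $\phi$ is null-homotopic in $X(M)$. ∎

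## 4. Homological stability

A *head* is a germ along $a\cup b$ of an orientation-preserving embedding into $\operatorname{int}M$. A *lifted head* is a head with a lift to $\widetilde M$. Fix a lift of $\partial M$. Then each vertex determines a lifted head through its tether. Write $v\approx w$ if the lifted heads of $v$ and $w$ are related by a compactly supported ambient isotopy of $\operatorname{int}M$.

**Lemma 4.1.** *Let $v,w$ be vertices with the same foot.*

1. *If $v\approx w$, then $w\in G^0(M)v$.*
2. *If $X(M)$ is connected, then $w\in G(M)v$.*

*Proof.* (1) We may assume that $v$ and $w$ agree on a regular neighbourhood $W\cong W_1$ of the head and have homotopic tethers. Removing $\operatorname{int}W$ does not change $\pi_1$. By (T1) and general position, the remaining parts of the tethers are isotopic relative to their ends. Their product neighbourhoods can then be matched up to a framing in $\pi_1SO(3)$.

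The twist along $\partial W$ changes this framing. That twist lies in $G^0(M)$, because the corresponding rotation of $\partial W$ extends to a circle action on $W$ rotating one factor of $\mathbb S$.

(2) Near the heads, a swap agrees with an element of $G(M)$. A path from $v$ to $w$ therefore gives an element of $G(M)$ matching their heads. Dragging the summand around a loop matches the lifts. Now apply (1). ∎

**Proof of Theorem A.** We work with discrete groups, as Nariman [Na] does for diffeomorphisms. Let $G_n=\mathrm{Homeo}_c(\operatorname{int}M_n)$, with the discrete topology. By the Mather–Thurston theorem [McD], $BG_n\to B\mathrm{Homeo}_\partial(M_n)$ is a homology isomorphism. It suffices to show that
$$s\colon H_k(G_{n-1})\to H_k(G_n)$$
is surjective for $n\ge2k+c-1$ and bijective for $n\ge2k+c$. Regard $M_n$ as a member of $\mathcal M$, and note that $\gamma(M_n)\ge n$.

*Stabilisers.* In this paragraph homeomorphisms may move the boundary. Call a homeomorphism between compact manifolds with boundary $\partial M$ *admissible* if its restriction to $\partial M$ is isotopic to the identity. On any compact subset of the interior, an admissible self-homeomorphism of $M_m$ agrees with an element of $G_m$. So it acts trivially on $H_*(G_m)$.

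For a simplex $\sigma$, let $M_n/\sigma$ be obtained by collapsing each core to its foot. It is a compact manifold with boundary $\partial M$ and interior $\operatorname{int}M_n-|\sigma|$. The given summands provide vertices $v_1,\dots,v_n$ with $M_n/\{v_{m+1},\dots,v_n\}\cong M_m$. The resulting inclusions of interiors induce the stabilisation maps.

Call a $p$-simplex *standard* if an admissible homeomorphism carries it to $\{v_{n-p},\dots,v_n\}$. By using swaps, this can be done in any order. For a standard $\sigma$ we get a canonical identification of the homology of its stabiliser with $H_*(G_{n-p-1})$. Under these identifications, passing to any codimension-one face induces $s$.

For $p<n$, standard $p$-simplices exist with any prescribed feet. For $p\le n-c$, the group $G_n$ is transitive on the $p$-simplices with given feet. This follows by applying Theorem 3.3 and Lemma 4.1(2) to one vertex at a time.

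*The spectral sequence.* Let $C_*$ be the augmented chain complex of the full simplex on the set $\mathbb R^3$. It is free and acyclic. In the augmented spectral sequence for the action of $G_n$ on $X(M_n)$,
$$E^1_{p,q}=C_p\otimes H_q(G_{n-p-1}),\qquad d^1=\partial\otimes s\qquad(-1\le p\le n-c).$$
In the next column the standard simplices give a summand of the same form. By Theorem 3.3, $E^\infty_{p,q}=0$ when $n\ge2(p+q)+c$.

We induct on $k$, the case $k=0$ being trivial. Suppose $q<k$, $p\ge0$ and $n-p\ge2q+c$. By induction, $s$ is injective on $H_q(G_{n-p-1})$, and the previous stabilisation maps onto this group. So $E^2_{p,q}=0$.

If $n\ge2k+c-1$, this applies whenever $p+q=k$ and $p\ge1$. Hence $E^2_{-1,k}=E^\infty_{-1,k}=0$, and $s$ is surjective.

If $n\ge2k+c$, it also applies whenever $p+q=k+1$ and $p\ge2$. Hence $E^2_{0,k}=0$. If $s(\xi)=0$ and $x\in\mathbb R^3$, then $x\otimes\xi$ lies in the image of $\partial\otimes s$. Applying the augmentation of $C_0$ gives $\xi=0$. ∎

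## 5. Stabilisation is injective

In this section $\pi$ has no element of order two, and $M\in\mathcal M$.

**Lemma 5.1.** *Suppose two lifted heads agree near one of their spheres, and their other spheres are homologous in $\widetilde M$. Then the lifted heads are isotopic.*

*Proof.* Say they agree near $a$. Smooth $\operatorname{int}M$ so that the first head is smooth. Outside a thin tubular neighbourhood of the common sphere, the second $b$-sphere is a disc with a geometric dual in the boundary. By Cha–Kim [CK, Theorem C], such a disc is isotopic rel boundary to a smooth one.

Now apply Gabai's light bulb theorem [Ga1, Theorem 1.2]; see also [ST]. In the absence of 2-torsion, it says that homotopic smooth spheres which have a common framed geometric dual, and coincide near it, are isotopic by an isotopy fixing a neighbourhood of the dual.

So we may assume that the $b$-spheres have the same image. The Alexander trick matches their parametrisations. Uniqueness of normal bundles and $\pi_2SO(2)=0$ match their germs. ∎

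The next lemma uses a second summand to supply dual spheres, in the spirit of [AKMRS].

**Lemma 5.2.** *Let $\{v,w\}$ and $\{v',w'\}$ be edges of $X(M)$. If $v\approx v'$ and $[w]=[w']$, then $w\approx w'$.*

*Proof.* Let $(a_1,b_1)$ and $(a_2,b_2)$ be the standard heads in $Q_2$. Tube $b_1$ to $b_2$ along an arc missing $a_1\cup a_2$, and call the result $b_{12}$. Consider smooth heads $u_0,\dots,u_3$ with underlying spheres
$$(a_1,b_1),\quad(a_1,b_{12}),\quad(a_2,b_{12}),\quad(a_2,b_2).$$
Consecutive heads share a sphere. So $u_{i+1}$ is isotopic in $Q_2$ to a head that agrees with $u_i$ near that sphere.

The two edges give embeddings $j,j'\colon Q_2\to M$ whose lifts induce the same map to $H_2(\widetilde M)$. By hypothesis, the lifted heads $ju_0$ and $j'u_0$ are isotopic. If $ju_i$ and $j'u_i$ are isotopic, then $ju_{i+1}$ and $j'u_{i+1}$ can be isotoped to agree near one sphere, so they are isotopic by Lemma 5.1. Three steps give $w\approx w'$. ∎

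**Proposition 5.3.** *If $\gamma(M)\ge c+2+p$, then two ordered $p$-simplices of $X(M)$ with the same classes and the same feet are related by $G^0(M)$.*

*Proof.* First let $p=0$. For a vertex $\alpha$ of $A(M)$, let $I_\alpha$ be the set of $\approx$-classes of vertices with class $\alpha$.

For an edge $\{\alpha,\beta\}$, define $I_\alpha\to I_\beta$ by sending $v$ to any vertex of class $\beta$ disjoint from $v$. Such a vertex exists by (T2) in $M-|v|$. By Lemma 5.2 this map is well defined, and it is inverse to the map $I_\beta\to I_\alpha$. These bijections are compatible around each triangle of $A(M)$, because (T2) extends a geometric edge to a geometric triangle over it.

We obtain a covering space of the 2-skeleton of $A(M)$ with fibres $I_\alpha$. The covering space is connected because $X(M)$ is connected. The base is simply connected by Proposition 2.1. So each $I_\alpha$ is a point, and Lemma 4.1(1) finishes this case.

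For $p>0$, match the vertices one at a time, working in the complement of those already matched. ∎

Let $Y(M)$ be the complex with vertices $(\alpha,x)$, where $\alpha$ is a vertex of $A(M)$ and $x\in\partial M$. Its simplices are the sets with mutually orthogonal classes and distinct feet.

**Lemma 5.4.** *If $\gamma(M)\ge2k+c$, then $Y(M)$ is $k$-connected.*

*Proof.* We prove this by induction on $k$, for any countable quadratic module and any infinite set of feet. The case $k=-1$ is clear.

Given a finite subcomplex of dimension at most $k$, choose an injection $\alpha\mapsto x_\alpha$ into the feet that it does not use. Replace its vertices $(\alpha,x)$ by $(\alpha,x_\alpha)$ one at a time. Each replacement is a homotopy by Lemma 2.2, applied to the complex for $\alpha^\perp$ with the feet $x,x_\alpha$ removed. The result lies in the graph of the injection, which is a copy of the $k$-connected complex of Proposition 2.1. ∎

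**Proof of Theorem B.** Let $M\in\mathcal M$ satisfy $\gamma(M)\ge c+5$. Put $\mathsf G=G^0(M)$, write $\mathsf G_\sigma$ for the stabiliser of a simplex $\sigma$, and put $\mathsf N_v=G^0(M-|v|)$. The kernel of the map from the mapping class group of $M-|v|$ to that of $M$ is $\mathsf G_v/\mathsf N_v$. We show that it is trivial.

Let $v,w\in\sigma$ and $g\in\mathsf G_\sigma$. There is a swap of $v$ and $w$ supported away from the support of $g$. Conjugating an isotopy by this swap shows that $g\in \mathsf N_v$ if and only if $g\in \mathsf N_w$. So
$$\mathsf N_\sigma=\mathsf N_v\cap\mathsf G_\sigma$$
does not depend on $v\in\sigma$.

For $\dim\sigma\le3$, the injection
$$\mathsf G_\sigma/\mathsf N_\sigma\longrightarrow\mathsf G_v/\mathsf N_v\tag{2}$$
is bijective. Indeed, if $g\in\mathsf G_v$, then Proposition 5.3 in $M-|v|$ gives an element of $\mathsf N_v$ carrying $g\sigma$ to $\sigma$.

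For a simplex $y$ of the 3-skeleton $Y^{(3)}$ of $Y(M)$, let $\mathcal G_y$ be the action groupoid of $\mathsf G$ on the simplices of $X(M)$ over $y$. It is nonempty by (T2) and connected by Proposition 5.3. The homotopy colimit of the spaces $B\mathcal G_y$ is the Borel construction of $\mathsf G$ acting on the 3-skeleton of $X(M)$. That skeleton is simply connected, so the homotopy colimit has fundamental group $\mathsf G$.

Let $\overline{\mathcal G}_y$ be the quotient of $\mathcal G_y$ by the normal subgroups $\mathsf N_\sigma$. By (2), all face functors between these quotient groupoids are equivalences. By Quillen's lemma [Qu, §1],
$$\operatorname{hocolim}_yB\overline{\mathcal G}_y\longrightarrow|Y^{(3)}|$$
is a quasifibration with fibre $B(\mathsf G_v/\mathsf N_v)$. Its base is 2-connected by Lemma 5.4. So its total space has fundamental group $\mathsf G_v/\mathsf N_v$.

The map between the two homotopy colimits therefore gives a homomorphism
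$$r\colon\mathsf G\to\mathsf G_v/\mathsf N_v$$
whose restriction to $\mathsf G_v$ is the quotient map.

By fragmentation [EK], $\mathsf G$ is generated by homeomorphisms supported in small balls. Each is conjugate in $\mathsf G$ to one supported in a ball missing $|v|$, which lies in $\mathsf N_v$ by the Alexander trick. Thus $r$ is trivial, and $\mathsf G_v=\mathsf N_v$.

Apply this to the manifold $M_{n+1}$ of the theorem and its last standard vertex $v$. This proves injectivity. If a homeomorphism of $M_{n+1}$ acts trivially on $\pi_1$ and $\pi_2$, Proposition 5.3 isotopes it to fix $v$. It then comes from a homeomorphism of $M_n$ acting trivially on $\pi_1$ and $\pi_2$. ∎

## 6. Smoothing pseudo-isotopies after stabilisation

In this section, calling a homeomorphism *smooth near* a set means that it is a local diffeomorphism there. Pseudo-isotopies are products near both ends. We use three further results.

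**(S1)** [CK, Theorem D]. A locally flat surface in a smooth 4-manifold is isotopic rel boundary to a smooth surface after stabilising the ambient manifold.

**(S2)** [KS]. Let $N=D^k\times\mathbb R^{4-k}$ with core $D=D^k\times0$, where $1\le k\le3$. Consider a codimension-zero embedding of $N\times I$ in a smooth 5-manifold that is smooth near $\partial N\times I\cup D\times\partial I$. There is a single obstruction
$$\kappa\in\pi_{k+1}(\mathrm{TOP}/\mathrm O)$$
to making it smooth near $D\times I$ by an isotopy compactly supported in the interior. This group is $\mathbb Z/2$ for $k=2$ and is zero for $k=1,3$. The obstruction is additive under concatenation in $I$.

**(S3)** [Q1]. A smooth simply connected 5-dimensional $h$-cobordism, with a product structure on its sides, becomes a smooth product rel sides after summing along an arc with enough copies of $\mathbb S\times I$.

### 6.1. Two applications of Rokhlin's theorem

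Let $T$ be either $D^3\times\mathbb R$ or the infinite cyclic cover of $(S^1\times D^3)\#8\mathbb S$. It is simply connected and spin, and the slices $D^3\times\{i\}$, $i\in\mathbb Z$, cut it into pieces of signature zero.

A *cross-section* is a compact connected locally flat 3-manifold $Y\subset T$ with boundary $S^2\times0$. It separates the two ends. Let $s(Y)$ be the signature of the region between $D^3\times\{-r\}$ and $Y$, for a large integer $r$.

**Lemma 6.1.** *Give $T\times I$ a smooth structure that is standard near $\partial T\times I$. Let $Y_i\subset T\times\{i\}$, $i=0,1$, be smooth cross-sections. Then there is a smooth spin cobordism rel boundary from $Y_0$ to $Y_1$ of signature $s(Y_1)-s(Y_0)$. If both are balls, this number is divisible by $16$.*

*Proof.* By smooth transversality, $Y_0\cup(S^2\times0\times I)\cup Y_1$ bounds a compact smooth hypersurface separating the ends. It inherits a spin structure. The compact 5-manifold between it and $D^3\times\{-r\}\times I$ has boundary of signature zero, so additivity of the signature gives the formula. The last claim is Rokhlin's theorem. ∎

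**Lemma 6.2.** *Let $N=D^2\times\mathbb R^2$, and form $N\#8\mathbb S$ away from the core $D$. There is a path of homeomorphisms $h_t$, compactly supported in the interior, such that $h_0$ is a diffeomorphism, $h_1$ is the identity near $D$, and the trace of $h_t$ has $\kappa=1$ along $D$.*

*Proof.* By Freedman's classification, $\#8\mathbb S\cong E\#(-E)$, where $E$ is the $E_8$ manifold. Let $h_1$ drag the summand $E$ once around a meridian of $D$. By (T3) there is a path $h_t$ from a diffeomorphism $h_0$ to $h_1$.

Suppose $\kappa=0$. Make the trace smooth near $D\times I$, and use it to pull back the product smooth structure. Restrict this structure to $V\times I$, where
$$V=(D^2\times\text{annulus})\#8\mathbb S\cong(S^1\times D^3)\#8\mathbb S$$
and the annulus has small inner radius and large outer radius. The structure is standard near $V\times0\cup\partial V\times I$.

Pass to the infinite cyclic cover. The standard slice $Y_0$ is a smooth ball at level $0$, and $Y_1=\tilde h_1^{-1}(Y_0)$ is a smooth ball at level $1$. The lift $\tilde h_1$ moves each copy of $E$ by one step and leaves the copies of $-E$ in place. So $s(Y_1)-s(Y_0)=\pm8$, contradicting Lemma 6.1. ∎

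This example is related to Galvin's stable realisation of the Casson–Sullivan invariant [Gal].

### 6.2. Proof of Theorem E

Let $F$ be a pseudo-isotopy from the identity to $f$. We may assume that it is the identity near $K_0\times I$, for a closed collar $K_0$ of $\partial M$. We are free to stabilise and to change $f$ by isotopy.

Write $M=K\cup W$, where $K$ is obtained from $K_0$ by attaching smooth handles of index $1$, $2$ and $3$, and $W\cong W_m$ meets $K_0$. Initially $W$ is the unique 4-handle. All stabilisations take place in small balls of $W$ near $K_0$, over which $F$ is the identity, so they only increase $m$.

We make $F$ smooth near $K\times I$, one handle at a time. Suppose it is smooth near $K'\times I$, where $K'$ is the union of $K_0$ and the earlier handles. Let $N=D^k\times\mathbb R^{4-k}$ be a neighbourhood of the next core $D$, with $\partial N\subset\partial K'$.

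The complement of $K'\cup D$ is connected. So we can extend thin fingers from $N$ to engulf stabilisation balls, one on each side of $D$ if $k=3$. The isotopies below are compactly supported in the interior of the stabilised $N$. An isotopy of $f$ is incorporated into $F$ by composing with its trace.

**Index 1.** Make $f$ smooth near $D$ by (T1). Then make $F$ smooth near $D\times I$ by (S2).

**Index 2.** Apply (S1) to $f(D)\subset f(N)$. With uniqueness of normal bundles, this makes $f$ smooth near $D$ after stabilisation and isotopy. If $\kappa(F)=0$, apply (S2).

Otherwise, choose a new $N$ with a fresh stabilisation ball and take $h_t$ from Lemma 6.2. Replace $F$ by the concatenation of the trace of $h_th_0^{-1}$ with $F\circ(h_1h_0^{-1}\times\mathrm{id})$. The new end map $fh_1h_0^{-1}$ is isotopic to $f$ and is smooth near $h_0(D)$. The obstruction along $h_0(D)$ is $1+1=0$. Transport the handle decomposition by the diffeomorphism $h_0$, and apply (S2).

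**Index 3.** We use a splitting argument of the kind introduced by Freedman and Taylor [FT]. Choose a smooth cross-section $Y$ in the smooth manifold $O=f(N)$. Apply Lemma 6.1 to the structure on $N\times I$ pulled back by $F$, and reverse the resulting cobordism. We get a smooth spin cobordism $Z$ from $Y$ to a 3-ball $B$, with signature $-s(Y)$. After spin surgeries, which preserve the signature, $Z$ is connected and has only 2-handles.

Cut $O$ along $Y$ and insert $Z\cup_B(-Z)$. The result is spin, and it is obtained from $O$ by surgery on the attaching circles of those handles. Since $O$ is simply connected, the result is diffeomorphic to $O\#n\mathbb S$, by a map that is the identity outside a compact subset of the interior. Thus $O\#n\mathbb S$ contains a smooth ball $B$ which agrees with $f(D)$ near the boundary.

For large $r$, the ball $B$ divides $f(D^3\times[-r,r])\#n\mathbb S$ into two simply connected spin manifolds with boundary $S^3$. Both have signature zero, by the choice of $Z$. By Freedman's classification they are homeomorphic to $W_p$ and $W_q$, with $p+q=n$.

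Stabilise $p$ times on one side of $D$ and $q$ times on the other. We then have a homeomorphism $\psi$ of $N\#n\mathbb S$, compactly supported in the interior, such that $f\psi$ maps a neighbourhood of $D$ diffeomorphically to a neighbourhood of $B$.

By (T3), $\psi$ is isotopic to a diffeomorphism $d$. So $f$ is isotopic to $f\psi d^{-1}$, which is smooth near $d(D)$. Transport the handle decomposition by $d$, and apply (S2).

In each of the three cases we finish by making the handle thin enough that $F$ is smooth over it.

**The last piece.** Now $F$ is smooth near $K\times I$. So $F(W\times I)$ is a smooth simply connected $h$-cobordism with a product structure on its sides. By (S3), after further stabilisation there is a smooth pseudo-isotopy $F'$ that starts at the identity and agrees with $F$ on $K\times I$. Let $f'$ be its end map.

Then $F'^{-1}F$ is supported in $W\times I$. Hence $f'^{-1}f$ is supported in $W$ and acts trivially on $H_2(W)$. By (T3), $f$ is isotopic to $f'$. ∎

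## 7. Proofs of the remaining results

We begin with two remarks on conventions.

First, a pseudo-isotopy of a closed 4-manifold can be made the identity on $D^4\times I$, by straightening this 1-handle in $M\times I$. This changes the end map by an isotopy, which can be taken smooth if the end map is smooth.

Second, one can stabilise a map by isotoping it to fix some balls and inserting summands there, as in [Ga2]. Two such choices differ by dragging the new summands around loops and twisting along their necks. The twists are smoothly isotopic to the identity, as in Lemma 4.1. Dragging around a nontrivial loop changes the classes of the summand in $\pi_2$. So two stabilisations of a map that both act trivially on $\pi_2$ are isotopic, smoothly in the smooth case.

**Proof of Theorem C.** Let $f$ be a homeomorphism of $M_n$ that is pseudo-isotopic to the identity. By the first remark we may assume that $\partial M\ne\emptyset$. By Theorem B it suffices to show that some stabilisation of $f$ is isotopic to the identity.

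Suppose the Kirby–Siebenmann invariant vanishes. After stabilisation the manifold is smooth. By Theorem E we may assume that $f$ is a diffeomorphism smoothly pseudo-isotopic to the identity.

Gabai [Ga2, Theorem 2.5] proves that such a diffeomorphism is stably isotopic to the identity if the Hatcher–Wagoner obstruction in $\mathrm{Wh}_2(\pi)$ vanishes. For torsion-free virtually polycyclic groups, $\mathrm{Wh}_2(\pi)=0$ by the Farrell–Jones conjecture, proved for these groups in [BFL]. By the second remark, Gabai's stabilisation agrees with ours.

If the Kirby–Siebenmann invariant is nonzero, extend $f$ by the identity to $M_n\#E$ and apply the previous case. Then extend the resulting isotopy over a further summand $-E$. Since $E\#(-E)\cong\#8\mathbb S$, a stabilisation of $f$ is isotopic to the identity. ∎

**Proof of Corollary D.** Here $h=1$, so Theorem C requires twelve summands.

(1) A closed 4-manifold with $\pi_1\cong\mathbb Z$ and $b_2-|\mathrm{sign}|\ge6$ is the sum of $S^1\times S^3$ and a simply connected manifold [HT]. Under our hypothesis that manifold has $b_2^\pm\ge13$. So its form splits off twelve hyperbolic planes, and it splits off $\#12\,\mathbb S$.

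Stong and Wang [SW] show that homotopy and pseudo-isotopy agree for homeomorphisms of $M$. They classify the orientation-preserving classes by the action on $\pi_1$ and $\pi_2$ and one $\mathbb Z/2$ invariant. Theorem C turns this into a classification up to isotopy.

(2) In the spin case the $\mathbb Z/2$ invariant is the action on the two spin structures [SW]. The twist along a nonseparating 3-sphere exchanges them and acts trivially on $\pi_1$ and $\pi_2$. Every isometry of $\pi_2$ is realised by a homeomorphism [FQ, §10.7; SW]. The action of an unbased map on $\pi_2$ is defined up to multiplication by powers of $t$. With Theorem C, this gives the stated group.

(3) Every homeomorphism of $S^1\times D^3$ is homotopic to the identity rel boundary, since the manifold is aspherical and its boundary carries $\pi_1$. It is therefore pseudo-isotopic to the identity, by the topological rigidity of $S^1\times D^4$ rel boundary [KS]. Stabilise twelve times and apply Theorem C. ∎

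**Proof of Corollary F.** By [OPRW, Theorem A], there is a diffeomorphism $f$ of a closed smooth 4-manifold $M$ that is topologically pseudo-isotopic, but not stably smoothly pseudo-isotopic, to the identity.

Arrange that the pseudo-isotopy fixes a ball, and apply Theorem E to the complement. For some $n\ge1$, the map $f\#\mathrm{id}$ on $M_n$ is topologically isotopic to a diffeomorphism $f'$ that is smoothly pseudo-isotopic to the identity. Both the isotopy and the pseudo-isotopy fix the ball. Put
$$g=f'^{-1}\circ(f\#\mathrm{id}).$$
This diffeomorphism is topologically isotopic to the identity.

Suppose some stabilisation of $g$ were smoothly isotopic to the identity. It would act on $\pi_2$ as an element of $\pi_1$, and this element would be trivial because the classes of the $n$ old summands are fixed. By the second remark, we could take the stabilisation in the fixed ball. Composing with $f'\#\mathrm{id}$ would show that a stabilisation of $f$ is smoothly pseudo-isotopic to the identity, a contradiction. ∎
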